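\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bF}{\mathbb F}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bM}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\tM}{\widetilde M}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
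\newcommand{\dorb}{d^{\mathrm{orb}}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Amenable Pinsker algebras for hyperbolic groups\\ of conformal dimension less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Peterson--Thom property and the coarseness of maximal amenable subalgebras for the von Neumann algebra of every hyperlinear hyperbolic group whose boundary has conformal dimension less than two. This includes hyperbolic limit groups and lattices in Fuchsian buildings with Menger curve boundary. The proof moves a subalgebra of vanishing $1$-bounded entropy into a free product along the flow of an $\ell^2$-cocycle, and applies strong convergence of random matrices there.
\end{abstract}

\maketitle

\section*{Introduction}

Peterson and Thom conjectured \cite{PT} that a diffuse amenable subalgebra of a free group factor lies in a unique maximal amenable subalgebra. Hayes \cite{H22} reduced this to a strong convergence statement for random matrices, which was proved by Belinschi--Capitaine and by Bordenave--Collins \cite{BeCa,BoCo}. The solution shows that every subalgebra $Q$ of a free group factor $M$ with $1$-bounded entropy $h(Q:M)\le 0$ is amenable. One says that such an $M$ has \emph{amenable Pinsker algebras}. This property also yields the coarseness conjecture of Hayes and Popa \cite{H18,Po21} and strong forms of solidity \cite{HJK}. Hayes, Jekel, Kunnawalkam Elayavalli and Nelson \cite{HJKN} carried these conclusions over to type $\mathrm{III}$ factors. Their strategy is to pass to an auxiliary algebra, the continuous core, in which the Pinsker algebras can be identified, and then to transfer the information back.

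In this article we also use Pinsker algebras, and a different auxiliary algebra, to study the \emph{Peterson--Thom conjecture for hyperbolic groups} \cite[Conjecture 5.7]{ACFI}. It predicts that $L(\Gamma)$ has unique maximal amenable extensions for every hyperbolic group $\Gamma$. These algebras are strongly solid \cite{CS}, and the conjectured absorption is known for the subalgebras coming from maximal amenable subgroups \cite{ACFI}, following \cite{BC}. The published cases of the full statement that we are aware of come from identifying $L(\Gamma)$ with an interpolated free group factor, as Shlyakhtenko did for surface groups \cite{Sh26}. The argument of \cite{H22} does not apply directly to other groups, because it needs random microstates for the whole algebra which both concentrate and converge strongly.

Recall that the (Ahlfors regular) \emph{conformal dimension} of $\partial\Gamma$ is the infimum of the dimensions of the Ahlfors regular metrics that are quasisymmetric to a visual metric. We write $L^2_\dagger(Q\le M)$ for the anticoarse space of an inclusion; see Section \ref{sec:entropy}.

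\begin{introthm}\label{A}
Let $\Gamma$ be a nonelementary, hyperlinear, hyperbolic group whose boundary has conformal dimension less than $2$. Then $M=L(\Gamma)$ has amenable Pinsker algebras. Consequently:
\begin{enumerate}[(i)]
\item every diffuse amenable $Q\le M$ is contained in a unique maximal amenable subalgebra;
\item if $P\le M$ is diffuse and maximal amenable, then the $P$-$P$ bimodule $L^2(M)\ominus L^2(P)$ embeds into a direct sum of copies of $L^2(P)\otimes L^2(P)$;
\item if $Q\le M^\omega$ is diffuse and amenable, then $W^*(L^2_\dagger(Q\le M^\omega))\cap M$ is amenable. In particular, $M$ is ultrastrongly solid in the sense of \cite{HJKN}.
\end{enumerate}
\end{introthm}

Theorem \ref{A} applies to hyperbolic limit groups, and to the graph product of copies of $\mathbb Z/q$ over a $p$-cycle when $3\le q\le p-2$; see Section \ref{sec:examples}. The latter groups have Menger curve boundary, so they act geometrically neither on a tree nor on a convex subset of $\mathbb H^2$ or $\mathbb H^3$. We do not know whether their factors embed into a free group factor.

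We do not prove the conjecture for all hyperbolic groups. The method requires Connes embeddability and an unbounded cocycle into the regular representation, so it says nothing about groups with property (T). On the other hand, hyperbolicity is used only to produce the cocycle. Let $\Gamma$ have a finite symmetric generating set $\Sigma$ and word length $|\cdot|$. We say that a $1$-cocycle $c\colon\Gamma\to\ell^2_\bR(\Gamma\times\{1,\dots,r\})$ for the left translation action has \emph{finite second moment} if
\[
\sum_{h,j}|h|^2\,c(\sigma)(h,j)^2<\infty\qquad\text{for all }\sigma\in\Sigma .
\]

\begin{introthm}\label{B}
Let $\Gamma$ be a finitely generated hyperlinear group, let $c$ be a cocycle with finite second moment, and let $\phi_t(u_g)=e^{-t\|c(g)\|^2}u_g$ be the associated semigroup on $L(\Gamma)$. Suppose that $P\le L(\Gamma)$ is nonamenable and $h(P:L(\Gamma))\le0$. Then there is a nonzero central projection $z\in P$ such that $Pz$ is diffuse and
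\[
\lim_{t\to0}\ \sup_{u\in\cU(Pz)}\|\phi_t(u)-u\|_2=0 .
\]
In particular, if $c$ is proper, then $L(\Gamma)$ has amenable Pinsker algebras.
\end{introthm}

The auxiliary algebra behind Theorem \ref{B} is a free product $M*L(\bF_r)$. We keep the microstates of $M$ fixed and randomize only the second free factor, so that nothing is required of $M$ beyond the existence of microstates. This gives the following estimate, whose constants do not depend on the embedding or on $r$.

\begin{introthm}\label{C}
Let $M$ be a Connes embeddable tracial von Neumann algebra with separable predual, and let $P\le M$ be nonamenable with $h(P:M)\le0$. Then there are a nonzero central projection $z\in P$ with $Pz$ diffuse, a finite set $F\subset P$, and a constant $C$ with the following property. For every $r\ge1$, every trace-preserving embedding $\alpha\colon M\to M*L(\bF_r)$, and every $u\in\cU(P)$,
\[
\|E_M(\alpha(uz))\|_2\ \ge\ \|z\|_2-C\max_{x\in F}\|\alpha(x)-x\|_2 .
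\]
\end{introthm}

Theorem \ref{C} has the form of Popa's spectral gap rigidity \cite{Po07}, and Theorem \ref{B} that of Peterson's $L^2$-rigidity \cite{Pe}, with vanishing entropy in place of a commutation hypothesis. The collapse of microstates in Section \ref{sec:collapse} adapts the argument of \cite{HJNS,H22}. Dilations of derivations into free products were used to bound free entropy dimension by Shlyakhtenko \cite{Sh09} and Dabrowski \cite{Da}, and to prove indecomposability results by Dabrowski--Ioana \cite{DI}. For free groups, flows like those of Section \ref{sec:flow} appear in the recent isomorphism of the free group factors \cite{OAI}; we use no result from that work. The boundary cocycle in Section \ref{sec:boundary} goes back to Bourdon--Pajot and Bourdon \cite{BP,Bo16}.

\tableofcontents

\section{Preliminaries}

We write $Q\le M$ for a unital von Neumann subalgebra, $\tr$ for the normalized trace on $\bM_N=M_N(\bC)$, and $\omega$ for a free ultrafilter on $\mathbb N$. For a finite tuple $y$ in a tracial algebra, $\|y\|_2^2=\sum_i\tau(y_i^*y_i)$.

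\subsection{Counting orbits}\label{sec:entropy}

For $Y,Y'\in\bM_N^m$, put $\dorb(Y,Y')=\min_{U\in\cU(N)}\|Y-UY'U^*\|_2$. Following \cite{HJKN}, we call $Q\le M$ \emph{entropy free} if $h(Q:M)\le0$. The entropy is defined by covering microstate spaces with $\dorb$-balls, and it does not depend on the choice of generators; see \cite{H18} and \cite[Appendix A]{HJK}. Taking real and imaginary parts of unitaries as generators gives the only consequence of the definition that we use.

\begin{lem}\label{lem:cover}
Let $Q\le M$ be entropy free, let $w\in\cU(Q)^m$, and let $\eps,\gamma>0$. There are a finite tuple $w'$ of unitaries in $M$ and an open neighborhood $\cO$ of the $*$-distribution of $(w,w')$ such that, for all large $N$, the set
\[
\{Y\in\cU(N)^m:\ \text{the $*$-distribution of $(Y,Y')$ lies in $\cO$ for some unitary tuple }Y'\}
\]
is covered by at most $e^{\gamma N^2}$ open $\dorb$-balls of radius $\eps$.
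\end{lem}

The \emph{anticoarse space} $L^2_\dagger(Q\le M)$ is the intersection of the kernels of all bounded $Q$-$Q$ bimodular maps $L^2(M)\to L^2(Q)\otimes L^2(Q)$. Its orthogonal complement embeds into a direct sum of copies of $L^2(Q)\otimes L^2(Q)$. If $Q$ is diffuse, it contains the normalizer of $Q$, and hence $Q$ itself \cite[Propositions 3.2 and 3.3]{H18}. The following properties are collected in \cite[Section 2]{HJK}.
\begin{enumerate}[(E1)]
\item If $Q_1\le Q_2\le M_2\le M_1$, then $h(Q_1:M_1)\le h(Q_2:M_2)$.
\item Amenable subalgebras are entropy free. A diffuse entropy free $Q\le M$ is contained in a largest entropy free subalgebra, its \emph{Pinsker algebra}.
\item If $Q\le M$ is diffuse and entropy free, then $W^*(L^2_\dagger(Q\le M))\le M$ is entropy free.
\item If $Q\le M$, then $h(Q:M)=h(Q:M^\omega)$.
\end{enumerate}

\subsection{Keeping norms in check}

We need the tensor form of strong convergence \cite{BeCa}; see also \cite{CGvH}.

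\begin{thm}\label{thm:strong}
Let $G,G'$ be independent $n$-tuples of independent normalized $d\times d$ GUE matrices, and let $x$ be a free standard semicircular $n$-tuple. For every noncommutative polynomial $p$,
\[
\|p(G\otimes1,1\otimes G')\|\longrightarrow\|p(x\otimes1,1\otimes x)\|_{C^*(x)\otimes_{\min}C^*(x)}
\]
in probability as $d\to\infty$.
\end{thm}

Injective $*$-homomorphisms are completely isometric, so the same holds for polynomials with matrix coefficients of a fixed size.

We also use two results of Haagerup \cite[Lemmas 2.2 and 2.4]{Ha}. First, if a finite von Neumann algebra $P$ is not amenable, then there are a nonzero central projection $z$ and unitaries $p_1,\dots,p_m\in P$ with
\begin{equation}\label{eq:gap}
\lambda:=\frac1m\Big\|\sum_i zp_i\otimes\overline{zp_i}\Big\|_{\min}<1 .
\end{equation}
Second, $\|\sum_i a_i\otimes\overline{b_i}\|_{\min}^2\le\|\sum_i a_i\otimes\overline{a_i}\|_{\min}\|\sum_i b_i\otimes\overline{b_i}\|_{\min}$ for all operators $a_i,b_i$. Hence \eqref{eq:gap} implies
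\begin{equation}\label{eq:CS}
\frac1m\Big\|\sum_i zp_i\otimes v_i\Big\|_{\min}\le\sqrt\lambda\qquad\text{for all unitaries }v_1,\dots,v_m .
\end{equation}
Note that $Pz$ is diffuse. Otherwise it has a matrix algebra as a direct summand, and then $\lambda=1$.

\section{Entropy free subalgebras of free products}\label{sec:free}

Throughout this section, $M$ is Connes embeddable with separable predual. We fix a trace-preserving embedding $M\le\cD:=\prod_{k\to\omega}\bM_k$. Let $s_1,\dots,s_r$ be a free standard semicircular family and put $\tM=M*W^*(s_1,\dots,s_r)\cong M*L(\bF_r)$.

\subsection{Setting the stage}

For each $k$, choose a basis $(b_\beta)_{\beta\le k^2}$ of $\bM_k$ consisting of self-adjoint matrices that are orthonormal for $\tr$. Let $\ell_{j,\beta}$, for $j\le r$ and $\beta\le k^2$, be the creation operators on the full Fock space $\cF_k$ over $\bC^{rk^2}$. Put
\[
\cT_k=\bM_k\otimes B(\cF_k),\qquad A_k=\bM_k\otimes C^*(\ell_{j,\beta}+\ell_{j,\beta}^*),\qquad L_{j,k}=\frac1k\sum_\beta b_\beta\otimes\ell_{j,\beta}.
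\]
Let $E_k\colon\cT_k\to\bM_k$ be the slice map of the vacuum state. Then $\tau_k=\tr\circ E_k$ is a trace on $A_k$. Since $\sum_\beta b_\beta ab_\beta=k^2\tr(a)1$, we have
\begin{equation}\label{eq:toeplitz}
L_{i,k}^*\,a\,L_{j,k}=\delta_{ij}\tr(a)1\qquad(a\in\bM_k).
\end{equation}
The elements $S_{j,k}=L_{j,k}+L_{j,k}^*\in A_k$ form a free standard semicircular family which is free from $\bM_k$.

Consider the $C^*$-algebras of bounded sequences
\[
\cM=\prod_k\bM_k\ \subset\ \cA=\prod_kA_k\ \subset\ \cT=\prod_k\cT_k ,
\]
and write $L_j=(L_{j,k})_k$, $S_j=(S_{j,k})_k$, and $\bE=(E_k)_k\colon\cT\to\cM$. Let $x\mapsto\dot x$ be the quotient map from $\cA$ onto the tracial ultraproduct $\prod_{k\to\omega}(A_k,\tau_k)$. The $\dot S_j$ are free semicircular elements which are free from $\cD$, so we identify $\tM$ with $W^*(M,\dot S_1,\dots,\dot S_r)$. The map $\bE$ induces the trace-preserving conditional expectation onto $\cD$. By freeness,
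\begin{equation}\label{eq:lift}
\text{if }x\in\cA\text{ and }\dot x\in\tM,\text{ then the image of }\bE(x)\text{ in }\cD\text{ is }E_M(\dot x).
\end{equation}

Call a unitary $f\in\cA$ \emph{explicit} if $f=\exp(ip(a,S))$, where $p$ is a self-adjoint noncommutative polynomial and $a$ is a finite tuple of self-adjoint elements of $\cM$ whose images lie in $M$. The images $\dot f$ of explicit unitaries are $\|\cdot\|_2$-dense in $\cU(\tM)$, since $\|e^{iy}-e^{iy'}\|_2\le\|y-y'\|_2$ for self-adjoint $y,y'$.

\subsection{A controlled collapse}\label{sec:collapse}

We now turn vanishing entropy into an almost invariant vector. The point is that the creation operators $L_j$ continue to act on the resulting Hilbert space.

\begin{prop}\label{prop:vector}
Let $Q\le\tM$ be entropy free, let $w_1,\dots,w_m\in\cU(Q)$, and let $\delta>0$. There are a unital $*$-representation of $\cT$ on a Hilbert space $\cH$, a unit vector $\xi\in\cH$, and unitaries $v_1,\dots,v_m$ on $\cH$ commuting with $\cT$, such that:
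\begin{enumerate}[(a)]
\item a bounded sequence of scalars acts as its limit along $\omega$;
\item $\|x\xi\|=\|\dot x\|_2$ for all $x\in\cA$;
\item $\|xv_i\xi-\xi\|\le\|\dot x-w_i\|_2+\delta$ for all $x\in\cA$ and $i\le m$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\eps=\delta/7$. Choose a tuple $f=(f_1,\dots,f_m)$ of explicit unitaries with $\|\dot f-w\|_2<\eps$. If $W$ is an $r$-tuple of self-adjoint matrices in $\bM_k\otimes\bM_d$, let $f^{(k)}(W)$ be the tuple obtained from the formulas defining $f$ by substituting $a_k\otimes1$ for $a$ and $W$ for $S$. On the set where all $\|W_j\|\le3$, the map $W\mapsto f^{(k)}(W)$ is $\|\cdot\|_2$-Lipschitz, with a constant $L>0$ that does not depend on $k$ or $d$. Put $\rho=\eps/L$ and $\gamma=\rho^2/8$.

Let $w'$ and $\cO$ be given by Lemma \ref{lem:cover} for $Q\le\tM$, $w$, $\eps$, and $\gamma$. Choose tuples $g,g'$ of explicit unitaries whose images are so close to $w,w'$ that the $*$-distribution of $(\dot g,\dot g')$ lies in $\cO$ and $\|\dot g-\dot f\|_2<\eps$. For all $k$ in some set belonging to $\omega$, the $k$-th coordinates of $g,g',f$ satisfy these two conditions in $(A_k,\tau_k)$. Fix such a $k$.

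\medskip
\noindent\emph{Step 1: two independent samples are almost conjugate.} Let $G_{j,\beta}$ be independent $d\times d$ GUE matrices, let $N=kd$, and put
\[
W_j=\frac1k\sum_\beta b_\beta\otimes G_{j,\beta}.
\]
The tuple $W$ has density proportional to $\exp(-N^2\|W\|_2^2/2)$, so it consists of independent $N\times N$ GUE matrices. Let $\Omega_d$ be the event that
\begin{itemize}
\item $\|W_j\|\le3$ for all $j$,
\item the $*$-distribution of $(g^{(k)}(W),g'^{(k)}(W))$ lies in $\cO$, and
\item $\|g^{(k)}(W)-f^{(k)}(W)\|_2<\eps$.
\end{itemize}
By Voiculescu's asymptotic freeness theorem, $\bP(\Omega_d)\to1$ as $d\to\infty$. On $\Omega_d$, the tuple $f^{(k)}(W)$ lies in one of at most $e^{\gamma N^2}$ balls of $\dorb$-radius $2\eps$. So for large $d$ there is a tuple $Y$ such that
\[
\Xi=\{W\in\Omega_d:\dorb(f^{(k)}(W),Y)<2\eps\}
\]
has probability at least $\frac12e^{-\gamma N^2}$. Gaussian concentration \cite{Le} gives
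\[
\bP(\Xi)\,\bP\big(\operatorname{dist}_{\|\cdot\|_2}(W,\Xi)\ge\rho\big)\le e^{-N^2\rho^2/4}.
\]
The second factor is therefore at most $2e^{-\gamma N^2}$. By the Lipschitz bound, $\dorb(f^{(k)}(W),Y)<3\eps$ with probability tending to $1$. Let $G'$ be an independent copy of $G$, and define $W'$ accordingly. With probability tending to $1$, there is then a unitary $U\in\bM_N$ with
\begin{equation}\label{eq:conj}
\big\|f_i^{(k)}(W)\,U\,f_i^{(k)}(W')^*-U\big\|_2<6\eps\qquad(i\le m).
\end{equation}

\medskip
\noindent\emph{Step 2: the limit $d\to\infty$.} Identify $L^2(\bM_N)$ with $\bC^N\otimes\bC^N$, so that $X\mapsto AXB^*$ becomes $A\otimes\overline B$. The entrywise conjugate $\overline{G'}$ is again a GUE tuple. By a diagonal argument, choose one sample for each large $d$ so that \eqref{eq:conj} holds, $G$ converges in distribution, and the conclusion of Theorem \ref{thm:strong} holds for $(G,\overline{G'})$ and all polynomials.

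The unit vectors $U\in L^2(\bM_N)$ define functionals on the formal polynomials in the commuting families $(\bM_k,G)\otimes1$ and $1\otimes(\bM_k,\overline{G'})$. By Theorem \ref{thm:strong}, a cluster point of these functionals is bounded by the norm of $A_k\otimes_{\min}A_k$. It thus defines a state $\varphi_k$ on that algebra. Since $\ip{AU,U}=\tr(A)$, the restriction of $\varphi_k$ to $A_k\otimes1$ is $\tau_k$. Let $v_{i,k}\in A_k$ be the unitary obtained by substituting semicircular elements for $\overline{G'}$ in $\overline{f_i^{(k)}(W')}$. The exponential series converges uniformly on bounded sets, so \eqref{eq:conj} yields
\[
\varphi_k\big(|f_{i,k}\otimes v_{i,k}-1|^2\big)\le(6\eps)^2 .
\]

\medskip
\noindent\emph{Step 3: the limit $k\to\omega$.} For the remaining $k$, put $\varphi_k=\tau_k\otimes\tau_k$ and $v_{i,k}=1$. Extend each $\varphi_k$ to a state on $\cT_k\otimes_{\min}A_k$, and let $(\cH_k,\xi_k)$ be its GNS space. Let $\cH$ be the Hilbert space ultraproduct of the $\cH_k$, with $\xi=(\xi_k)_k$ and $v_i=(1\otimes v_{i,k})_k$. The algebra $\cT$ acts through the first tensor leg. Properties (a) and (b) are clear, and $\|f_iv_i\xi-\xi\|\le6\eps$. Finally, $\|(x-f_i)v_i\xi\|=\|\dot x-\dot f_i\|_2\le\|\dot x-w_i\|_2+\eps$ by (b). This gives (c).
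\end{proof}

\subsection{Finding the vacuum}

The next lemma splits $\cH$ into a part on which $M$ acts coarsely and a part on which compression computes $E_M$.

\begin{lem}\label{lem:vacuum}
Let $\cT$ be represented on $\cH$ so that Proposition \ref{prop:vector}(a) holds. Let $1-e$ be the projection onto the closed span of $\{aL_j\zeta: a\in\cM,\ j\le r,\ \zeta\in\cH\}$. Then:
\begin{enumerate}[(i)]
\item $e$ commutes with $\cM$ and with the commutant $\cT'$;
\item $efe=\bE(f)e$ for every explicit unitary $f$;
\item there is a unitary $(1-e)\cH\cong L^2(\cD)\otimes\bC^r\otimes\cH$ which carries $av$ to $\dot a\otimes1\otimes v$ for all $a\in\cM$ and $v\in\cT'$.
\end{enumerate}
\end{lem}

\begin{proof}
The span in question is invariant under the $*$-algebras $\cM$ and $\cT'$, which gives (i).

By \eqref{eq:toeplitz}, the $*$-algebra generated by $\cM$ and the $L_j$ is spanned by the words
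\[
x=a_0L_{j_1}a_1\cdots L_{j_p}\,a_p\,L_{i_1}^*a_{p+1}\cdots L_{i_q}^*a_{p+q}\qquad(a_0,\dots,a_{p+q}\in\cM).
\]
If $p+q>0$, then $\bE(x)=0$. In that case $exe=0$ as well, because $eaL_j=0$ and $L_j^*ae=0$ for $a\in\cM$. If $p=q=0$, then $exe=xe=\bE(x)e$. Explicit unitaries lie in the norm closure of this $*$-algebra, so (ii) follows.

Finally, \eqref{eq:toeplitz} and (a) give $\ip{aL_j\zeta,bL_i\zeta'}=\delta_{ij}\tau(\dot b^*\dot a)\ip{\zeta,\zeta'}$. Thus $aL_j\zeta\mapsto\dot a\otimes\delta_j\otimes\zeta$ extends to the unitary in (iii).
\end{proof}

\section{Cocycles and free dilations}

\subsection{Going with the flow}\label{sec:flow}

Let $\Gamma$ be finitely generated, put $\cK=\ell^2(\Gamma\times\{1,\dots,r\})$, and let $c\colon\Gamma\to\cK$ be a real cocycle with finite second moment. Thus $c(gh)=c(g)+gc(h)$. Put $M=L(\Gamma)$ and $\tM=M*W^*(s_1,\dots,s_r)$. Our goal is to exponentiate the derivation of $\tM$ determined by
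\[
u_g\mapsto i\,s(c(g))u_g,\qquad s_j\mapsto0 .
\]
We use the standard model $L^2(\tM)=\cF(\cK)\otimes\ell^2(\Gamma)$, where $\cF(\cK)$ is the full Fock space with vacuum vector $\Omega$. Here $u_g$ acts by left translation on every leg. For real $\zeta\in\cK$, the semicircular element $s(\zeta)=\ell(\zeta)+\ell(\zeta)^*$ belongs to $\tM$, and $s_j=s(\delta_{(1,j)})$. The trace vector is $\Omega\otimes\delta_1$, and $L^2(M)=\Omega\otimes\ell^2(\Gamma)$.

An orthonormal basis is given by the \emph{words}
\[
w=\delta_{x_1}\otimes\cdots\otimes\delta_{x_n}\otimes\delta_g,\qquad x_p=(h_p,j_p)\in\Gamma\times\{1,\dots,r\},\quad n\ge0 .
\]
We set $h_0=1$ and $h_{n+1}=g$, and view $w$ as a path from $1$ to $g$ with $n$ stops. Let $\cD_0$ be the linear span of the words. It is the image in $L^2(\tM)$ of the $*$-algebra $\tM_0$ generated by the $u_g$ and the $s_j$. Define $T\colon\cD_0\to L^2(\tM)$ by
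\[
Tw=\sum_{p=0}^n\delta_{x_1}\otimes\cdots\otimes\delta_{x_p}\otimes\big(c(h_{p+1})-c(h_p)\big)\otimes\delta_{x_{p+1}}\otimes\cdots\otimes\delta_{x_n}\otimes\delta_g .
\]
The adjoint $T^*$ deletes one stop, so it maps $\cD_0$ into $\cD_0$. Let $H=T+T^*$, with domain $\cD_0$. This is a symmetric operator which annihilates the trace vector.

\begin{lem}\label{lem:comm}
On $\cD_0$ we have $[H,u_g]=s(c(g))u_g$ and $[H,s_j]=0$.
\end{lem}

\begin{proof}
We have $c(gh_1)=c(g)+gc(h_1)$ and $c(gh_{p+1})-c(gh_p)=g(c(h_{p+1})-c(h_p))$. Hence $[T,u_g]=\ell(c(g))u_g$. Replacing $g$ by $g^{-1}$, taking adjoints, and using $gc(g^{-1})=-c(g)$, we get $[T^*,u_g]=\ell(c(g))^*u_g$. This proves the first identity.

Put $\ell_j=\ell(\delta_{(1,j)})$. Since $c(1)=0$, we have $[T,\ell_j]=0$, and hence $[T^*,\ell_j^*]=0$. In $\ell_j^*Tw$, the terms with $p\ge1$ add up to $T\ell_j^*w$, while the term with $p=0$ is $c(h_1)(1,j)\,w$. So $m_j=[\ell_j^*,T]$ is diagonal with real entries. Taking adjoints gives $[T^*,\ell_j]=m_j$, and therefore $[H,s_j]=-m_j+m_j=0$.
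\end{proof}

The moment condition is used only in the next lemma.

\begin{lem}\label{lem:esa}
The operator $H$ is essentially self-adjoint.
\end{lem}

\begin{proof}
Let $\Lambda$ be the self-adjoint operator which is diagonal in the basis of words, with eigenvalues
\[
\Lambda(w)=1+n+\sum_{p=0}^n|h_p^{-1}h_{p+1}|.
\]
Then $\Lambda\ge1$, and $\cD_0$ is a core for $\Lambda$. By Nelson's commutator theorem \cite[Theorem X.37]{RS}, it suffices to find a constant $C$ such that
\begin{equation}\label{eq:nelson}
\|H\zeta\|\le C\|\Lambda\zeta\|,\qquad|\operatorname{Im}\ip{H\zeta,\Lambda\zeta}|\le C\ip{\Lambda\zeta,\zeta}\qquad(\zeta\in\cD_0).
\end{equation}

Fix a geodesic between each pair of elements of $\Gamma$. Summing over the edges $(y,y\sigma)$ of the geodesic from $h_p$ to $h_{p+1}$ gives $c(h_{p+1})-c(h_p)=\sum yc(\sigma)$. Define a \emph{move} $\mu$ to consist of a word $o(\mu)$, an index $p$, one such edge $(y,y\sigma)$, and a point $x=(h,j)$. Let $t(\mu)$ be the word obtained by inserting the stop $x$ after the $p$-th stop of $o(\mu)$, and put $k_\mu=c(\sigma)(y^{-1}h,j)$. Then
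\[
Tw=\sum_{o(\mu)=w}k_\mu\,t(\mu).
\]
Because $y$ lies on a geodesic from $h_p$ to $h_{p+1}$, the increment $\Delta_\mu=\Lambda(t(\mu))-\Lambda(o(\mu))$ satisfies $1\le\Delta_\mu\le1+2|y^{-1}h|$. Let
\[
K=\max_{\sigma\in\Sigma}\sum_{h,j}(1+2|h|)^2c(\sigma)(h,j)^2<\infty.
\]
For every word $w$ we have
\begin{equation}\label{eq:counts}
\sum_{o(\mu)=w}k_\mu^2\Delta_\mu^2\le K\Lambda(w),\qquad\#\{\mu:t(\mu)=w\}\le2\Lambda(w).
\end{equation}
The first bound holds because the geodesics joining consecutive points of $w$ have at most $\Lambda(w)$ edges in total. For the second, a move ending at $w$ is determined by the index $p$ of the inserted stop in $w$ and by an edge of the geodesic from $h_{p-1}$ to $h_{p+1}$. That geodesic has at most $|h_{p-1}^{-1}h_p|+|h_p^{-1}h_{p+1}|$ edges.

Write $\zeta(w)$ for the coordinates of $\zeta\in\cD_0$. We have $\Lambda(o(\mu))\le\Lambda(t(\mu))\le2\Delta_\mu\Lambda(o(\mu))$. The Cauchy--Schwarz inequality and \eqref{eq:counts} give
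\begin{align*}
\|T\zeta\|^2&\le\sum_\mu2\Lambda(t(\mu))\,k_\mu^2\,|\zeta(o(\mu))|^2\le4K\|\Lambda\zeta\|^2,\\
\|T^*\zeta\|^2&\le\sum_\mu K\Lambda(o(\mu))\,|\zeta(t(\mu))|^2\le2K\|\Lambda\zeta\|^2 .
\end{align*}
Moreover,
\begin{align*}
|\operatorname{Im}\ip{H\zeta,\Lambda\zeta}|
&=\Big|\sum_\mu k_\mu\Delta_\mu\operatorname{Im}\big(\zeta(o(\mu))\overline{\zeta(t(\mu))}\big)\Big|\\
&\le\Big(\sum_\mu k_\mu^2\Delta_\mu^2|\zeta(o(\mu))|^2\Big)^{1/2}\Big(\sum_\mu|\zeta(t(\mu))|^2\Big)^{1/2}\le\sqrt{2K}\,\ip{\Lambda\zeta,\zeta}.
\end{align*}
This proves \eqref{eq:nelson}.
\end{proof}

From now on $H$ denotes the closure. The next lemma is a case of a theorem of Bratteli and Robertson \cite{BR}, and we include a short proof.

\begin{lem}\label{lem:aut}
For each $\theta\in\bR$, the unitary $e^{i\theta H}$ on $L^2(\tM)$ restricts to a trace-preserving automorphism $\alpha_\theta$ of $\tM$.
\end{lem}

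\begin{proof}
Put $D=iH$. By Lemma \ref{lem:comm}, $D$ restricts to a $*$-derivation $\tM_0\to\tM$. Also $\tau\circ D=0$, since $H$ is symmetric and $H1=0$. Let $x\in\tM_0$ be self-adjoint, and let $f$ be a polynomial with primitive $F$. Then $\tau(D(x)f(x))=\tau(D(F(x)))=0$. By uniform approximation, this also holds for $f(t)=\max(t-1,0)$. This $f$ acts as a $\|\cdot\|_2$-contraction on self-adjoint elements, and $\tM_0$ is a $*$-invariant core for $D$. Hence $\ip{Dx,f(x)}=0$ for every self-adjoint $x$ in the domain of $D$.

Now let $y\in L^2(\tM)$ be self-adjoint with $y\le1$, let $\eps\in\bR$, and put $x=(1-\eps D)^{-1}y$. Then $x$ is self-adjoint, and
\[
\|f(x)\|_2^2=\ip{x-1,f(x)}=\ip{y-1,f(x)}\le0 .
\]
So $x\le1$. The resolvents fix $1$, so they preserve positivity, and hence so does $e^{\theta D}$. The same argument applies to $M_2(\tM)$. Thus $e^{\theta D}$ restricts to a unital, trace-preserving, $2$-positive map of $\tM$ with a $2$-positive inverse. By the Kadison--Schwarz inequality, such a map is an automorphism.
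\end{proof}

Composing many short flows with fresh noise recovers the semigroup $\phi_t$ of Theorem \ref{B}.

\begin{prop}\label{prop:dilate}
For every $t>0$ there are trace-preserving embeddings $\beta_n\colon M\to M*L(\bF_{rn})$ such that $\|E_M(\beta_n(x))-\phi_t(x)\|_2\to0$ for all $x\in M$.
\end{prop}

\begin{proof}
Each subspace $\cF(\cK)\otimes\delta_g$ reduces $H$. Hence $E_M(\alpha_\theta(u_g))=\psi_\theta(g)u_g$, where
\[
\psi_\theta(g)=\ip{e^{i\theta H}(\Omega\otimes\delta_g),\Omega\otimes\delta_g}.
\]
Since $H(\Omega\otimes\delta_g)=c(g)\otimes\delta_g$, the spectral measure of $H$ in this vector has mean $0$ and variance $\|c(g)\|^2$. So $\psi_\theta(g)=1-\frac12\theta^2\|c(g)\|^2+o(\theta^2)$ for each fixed $g$.

Fix $n$ and put $\theta=\sqrt{2t/n}$. Let $B_1,\dots,B_n$ be copies of $W^*(s_1,\dots,s_r)$, and let $M_l=M*B_1*\cdots*B_l$. Define embeddings $\pi_l\colon M\to M_l$ by $\pi_0=\id$ and
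\[
\pi_l\colon\ M\xrightarrow{\ \alpha_\theta\ }M*B_l\xrightarrow{\ \pi_{l-1}*\id\ }M_{l-1}*B_l .
\]
Evaluating on reduced words shows that $E_{M_{l-1}}\circ(\pi_{l-1}*\id)=\pi_{l-1}\circ E_M$. By induction, $\beta_n:=\pi_n$ satisfies $E_M(\beta_n(u_g))=\psi_\theta(g)^nu_g$. These coefficients have modulus at most $1$ and converge to $e^{-t\|c(g)\|^2}$ as $n\to\infty$. The claim follows by dominated convergence.
\end{proof}

\subsection{Reading the boundary}\label{sec:boundary}

\begin{prop}\label{prop:cocycle}
Let $\Gamma$ be a nonelementary hyperbolic group whose boundary has conformal dimension less than $2$. Then $\Gamma$ has a proper cocycle with finite second moment.
\end{prop}

\begin{proof}
Let $(\cdot|\cdot)$ be the Gromov product based at $1$, and let $d\asymp e^{-a(\cdot|\cdot)}$ be a visual metric. Choose a metric $\rho$ on $\partial\Gamma$ which is quasisymmetric to $d$ and Ahlfors regular of dimension $\varkappa<2$. Let $\nu$ be its Hausdorff measure.

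There is a constant $C_0$ such that for every $g\in\Gamma$ we can choose $\xi_g\in\partial\Gamma$ with $(g|\xi_g)\ge|g|-C_0$. By hyperbolicity, there is a constant $C_1$ such that the ball
\[
B_g=\{\eta\in\partial\Gamma:d(\xi_g,\eta)\le C_1e^{-a|g|}\}
\]
contains $\xi_{g\sigma}$ for all $\sigma\in\Sigma$. If $\eta\in B_g$, then $g$ lies within a uniformly bounded distance of a geodesic ray from $1$ to $\eta$. So the balls $B_g$ with $|g|=n$ have overlap bounded independently of $n$.

Put $R(g)=\max_{\eta\in B_g}\rho(\xi_g,\eta)$. By quasisymmetry there is $C_2\ge1$ such that $\rho(\xi_g,\eta)\le C_2\,\rho(\xi_g,\eta')$ whenever $\eta\in B_g$ and $\eta'\notin B_g$. Thus $B_g$ contains the open $\rho$-ball of radius $R(g)/C_2$ around $\xi_g$. Ahlfors regularity gives
\[
\sum_{|g|=n}R(g)^\varkappa\lesssim\sum_{|g|=n}\nu(B_g)\lesssim1 .
\]
The boundary is compact and uniformly perfect, so the quasisymmetry $(\partial\Gamma,d)\to(\partial\Gamma,\rho)$ is H\"older continuous \cite[Corollary 11.5]{He}. Hence $R(g)\lesssim e^{-a'|g|}$ for some $a'>0$, and
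\begin{equation}\label{eq:decay}
\sum_{|g|=n}R(g)^2\lesssim e^{-a'(2-\varkappa)n}.
\end{equation}

By hyperbolicity, there are $n_0$ and $C_3$ such that $(\xi_g|\xi_{g'})\le C_3$ whenever $(g|g')=0$ and $|g|,|g'|\ge n_0$. By compactness there is then $\eps>0$ such that $\rho(\xi_g,\xi_{g'})\ge3\eps$ for all such pairs. Choose an $\eps$-dense set $\{\eta_1,\dots,\eta_r\}$ in $(\partial\Gamma,\rho)$, put $F_j(g)=\rho(\xi_g,\eta_j)$, and define
\[
c(g)(h,j)=F_j(h^{-1}g)-F_j(h^{-1}).
\]
The cocycle identity is immediate. For $\sigma\in\Sigma$ we have $|c(\sigma)(h,j)|\le R(h^{-1})$. So \eqref{eq:decay} shows that $c$ takes values in $\ell^2$ and has finite second moment.

Finally, let $h$ lie on a geodesic from $1$ to $g$, at distance at least $n_0$ from both endpoints. Then $(h^{-1}|h^{-1}g)=0$, so $\rho(\xi_{h^{-1}},\xi_{h^{-1}g})\ge3\eps$. If $\eta_j$ is within $\eps$ of $\xi_{h^{-1}}$, then $|c(g)(h,j)|\ge\eps$. Therefore $\|c(g)\|^2\ge\eps^2(|g|-2n_0)$, and $c$ is proper.
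\end{proof}

\section{Proofs of main results}

\begin{proof}[Proof of Theorem \ref{C}]
Choose $z$, $p_1,\dots,p_m$, and $\lambda$ as in \eqref{eq:gap}. Recall that $Pz$ is diffuse. Put
\[
F=\{z,p_1,\dots,p_m\},\qquad\kappa=\frac2{1-\sqrt\lambda},\qquad C=8+3\kappa .
\]
Fix $r$, $\alpha$, and $u$, and let $\delta>\max_{x\in F}\|\alpha(x)-x\|_2$. We use the notation of Section \ref{sec:free}. By (E1),
\[
h(\alpha(P):\tM)\le h(\alpha(P):\alpha(M))=h(P:M)\le0 .
\]
Apply Proposition \ref{prop:vector} to $\alpha(P)$, the unitaries $\alpha(p_1),\dots,\alpha(p_m),\alpha(u)$, and $\delta$. We obtain $\cH$, $\xi$, and unitaries $v_1,\dots,v_m,v$. Let $e$ be the projection of Lemma \ref{lem:vacuum}. Lift $z$ and the $p_i$ to contractions $\hat z,\hat p_i\in\cM$.

\medskip
\noindent\emph{Step 1: $\hat z\xi$ is close to $e\cH$.} Put $X=\frac1m\sum_i\hat p_iv_i$. By Proposition \ref{prop:vector}(c), $\|X\xi-\xi\|\le2\delta$. By Lemma \ref{lem:vacuum}(iii), the restriction of $\hat zX$ to $(1-e)\cH$ is unitarily equivalent to $\frac1m\sum_izp_i\otimes1\otimes v_i$. This restriction has norm at most $\sqrt\lambda$ by \eqref{eq:CS}. It also agrees with the restriction of $\hat zX\hat z$, because $z$ is a central projection of $P$. Since $e$ commutes with $\hat z$ and $X$,
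\[
\|(1-e)\hat z\xi\|\le\|\hat zX(1-e)\xi\|+2\delta\le\sqrt\lambda\,\|(1-e)\hat z\xi\|+2\delta .
\]
So the vector $\eta=e\hat z\xi$ satisfies $\|\eta-\hat z\xi\|\le\kappa\delta$. In particular, $\|\eta\|\ge\|z\|_2-\kappa\delta$.

\medskip
\noindent\emph{Step 2: compressing $\alpha(u)$.} Choose an explicit unitary $f$ with $\|\dot f-\alpha(u)\|_2\le\delta$. Then $\|fv\xi-\xi\|\le2\delta$. Since $\alpha(u)$ commutes with $\alpha(z)$, we have $\|\dot fz-z\dot f\|_2\le4\delta$. By Proposition \ref{prop:vector}(b),
\[
\|fv\hat z\xi-\hat z\xi\|\le\|(f\hat z-\hat zf)v\xi\|+\|\hat z(fv\xi-\xi)\|\le6\delta .
\]
Hence $\|fv\eta-\eta\|\le(6+2\kappa)\delta$. By Lemma \ref{lem:vacuum}(i) and (ii), $efv\eta=v\,\bE(f)\eta$. It follows that
\[
\|\bE(f)\eta\|\ge\|\eta\|-(6+2\kappa)\delta\ge\|z\|_2-(6+3\kappa)\delta .
\]
On the other hand, $\bE(f)\eta=e\,\bE(f)\hat z\xi$. So \eqref{eq:lift} gives
\[
\|\bE(f)\eta\|\le\|E_M(\dot f)z\|_2=\|E_M(\dot fz)\|_2\le\|E_M(\alpha(uz))\|_2+2\delta .
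\]
Combining the last two inequalities, $\|E_M(\alpha(uz))\|_2\ge\|z\|_2-C\delta$. Now let $\delta$ decrease to $\max_{x\in F}\|\alpha(x)-x\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Put $M=L(\Gamma)$, and let $z,F,C$ be given by Theorem \ref{C}. Fix $t>0$, and let $\beta_n$ be as in Proposition \ref{prop:dilate}. For $x\in M$,
\[
\|\beta_n(x)-x\|_2^2=2\operatorname{Re}\ip{x-E_M(\beta_n(x)),x}\longrightarrow2\ip{x-\phi_t(x),x}.
\]
Put $\delta(t)=\max_{x\in F}\big(2\ip{x-\phi_t(x),x}\big)^{1/2}$, so that $\delta(t)\to0$ as $t\to0$. The constants in Theorem \ref{C} do not depend on the embedding or on the rank. We may therefore apply it to each $\beta_n$ and let $n\to\infty$, obtaining
\begin{equation}\label{eq:rigid}
\|\phi_t(u)\|_2\ge\|z\|_2-C\delta(t)\qquad(u\in\cU(Pz)).
\end{equation}
As $\phi_t$ is a positive contraction on $L^2(M)$, we get
\[
\|u-\phi_t(u)\|_2^2\le\|z\|_2^2-\|\phi_t(u)\|_2^2\le2C\delta(t).
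\]
This is the asserted uniform convergence.

Now suppose that $c$ is proper, so that each $\phi_t$ is compact on $L^2(M)$. Choose $t$ with $C\delta(t)<\|z\|_2$. Since $Pz$ is diffuse, it contains a sequence of unitaries tending weakly to $0$, and this contradicts \eqref{eq:rigid}. Hence no nonamenable subalgebra of $M$ is entropy free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{prop:cocycle} and Theorem \ref{B}, every entropy free subalgebra of $M$ is amenable. The consequences follow as they do for free group factors in \cite{H22,HJK}.

(i): By (E2), the Pinsker algebra of $Q$ contains every amenable subalgebra that contains $Q$. It is entropy free, so it is itself amenable.

(ii): By (E2) and (E3), $W^*(L^2_\dagger(P\le M))$ is entropy free, and hence amenable. It contains $P$, so it equals $P$. Thus $L^2_\dagger(P\le M)=L^2(P)$, and the orthogonal complement of this space embeds into a multiple of the coarse bimodule.

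(iii): By (E2) and (E3), $W^*(L^2_\dagger(Q\le M^\omega))$ is entropy free in $M^\omega$. By (E1) and (E4), its intersection with $M$ is entropy free in $M$, and hence amenable. This intersection contains $\mathcal N_{M^\omega}(Q)''\cap M$.
\end{proof}

\section{Applications to buildings and limit groups}\label{sec:examples}

For $p\ge5$ and $q\ge3$, let
\[
\Gamma_{p,q}=\big\langle\, a_i,\ i\in\mathbb Z/p\ \big|\ a_i^q=1,\ [a_i,a_{i+1}]=1\,\big\rangle .
\]
This group is a uniform lattice in a right-angled Fuchsian building, and its boundary is the Menger curve.

\begin{cor}
The conclusions of Theorem \ref{A} hold for $L(\Gamma)$, and for all of its von Neumann subalgebras, in each of the following cases:
\begin{enumerate}[(a)]
\item $\Gamma=\Gamma_{p,q}$ with $3\le q\le p-2$;
\item $\Gamma$ is a nonelementary hyperbolic limit group;
\item $\Gamma$ is a nonelementary hyperbolic group which acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex, and $\partial\Gamma$ has conformal dimension less than $2$.
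\end{enumerate}
\end{cor}

\begin{proof}
By (E1), having amenable Pinsker algebras passes to subalgebras, and (i)--(iii) were deduced from that property alone. All the groups listed are residually finite, and hence hyperlinear. This is classical for graph products of finite groups and for limit groups, and in case (c) it follows from Agol's theorem \cite{Ag}. It remains to bound the conformal dimension in (a) and (b).

(a): Bourdon \cite{Bo97} showed that $\partial\Gamma_{p,q}$ has conformal dimension
\[
1+\frac{\log(q-1)}{\operatorname{arccosh}\big((p-2)/2\big)} .
\]
This is less than $2$ exactly when $(q-1)+(q-1)^{-1}<p-2$, which holds for $3\le q\le p-2$.

(b): A hyperbolic limit group has a finite hierarchy of splittings over trivial or cyclic subgroups which terminates in free groups \cite{Se}. Carrasco and Mackay \cite{CM} showed that if a hyperbolic group splits as a finite graph of groups with elementary edge groups, then its conformal dimension is at most the maximum of $1$ and the conformal dimensions of the infinite vertex groups. By induction, $\partial\Gamma$ has conformal dimension at most $1$.
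\end{proof}

\end{document}
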